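\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{definition}
 \newtheorem{dfn}{Definition}[section]
 \newtheorem{remark}[dfn]{Remark}
\theoremstyle{plain}
 \newtheorem{thm}[dfn]{Theorem}
 \newtheorem{prop}[dfn]{Proposition}
 \newtheorem{lem}[dfn]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathbb G}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title{Time-periodic viscous flow past oscillating bodies:\\
Leray's flux problem in the axisymmetric case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Navier--Stokes equations in an exterior or bounded
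three-dimensional domain with a periodically moving boundary.
For axisymmetric configurations, swirl included, we prove that a time-periodic
weak solution exists without any restriction on the size of the deformation,
the translational velocity, the force, or the fluxes through the boundary
components. In particular, the bodies may change their volume by an arbitrary
amount. This solves the axisymmetric case of the time-periodic version of
Leray's flux problem. In bounded domains we also obtain an absorbing ball, and
the existence result extends to dihedral symmetry of high order.
The Leray--Hopf inequality, which fails for large fluxes, is replaced by a
Poincar\'e inequality with arbitrarily small constant that holds along
solutions. It is derived from a Morawetz estimate for swirl-free Euler flows
that involves only the Dirichlet integral.
\end{abstract}

\section{Introduction}

Let a viscous incompressible fluid fill a region $\Omega_t\subset\R^3$ whose
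boundary $\Gamma_t$ oscillates with period $T>0$. The main example is the
exterior of finitely many bodies that deform while they travel with mean
velocity $\kappa e_z$, but bounded regions are admitted as well. In the frame
that moves with the mean velocity, the velocity $u$ and the pressure $p$ satisfy
\begin{equation}\label{eq:NS}
\pd_tu-\nu\Delta u-\kappa\pd_zu+u\cdot\nabla u+\nabla p=f,\quad \dv u=0
\quad\text{in }\Omega_t,\qquad u|_{\Gamma_t}=h,
\end{equation}
and $u$ vanishes at infinity if $\Omega_t$ is unbounded. The viscosity $\nu>0$,
the force $f$ and the boundary velocity $h$ are given, and the data are
$T$-periodic. The question is whether there is always a $T$-periodic solution.

For large data, the difficulty lies in the fluxes
\[
F_j(t)=\int_{\Gamma_t^j}h\cdot n\dd S
\]
through the connected components $\Gamma_t^j$ of $\Gamma_t$. Under no-slip
conditions, $F_j$ is, up to its sign, the rate of change of the volume of the
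$j$-th body. Nonzero fluxes therefore occur as soon as a body pulsates. If all
$F_j$ vanish, then $h$ has solenoidal extensions $U$ that satisfy the
Leray--Hopf inequality
\begin{equation}\label{eq:LH}
\Big|\int_{\Omega_t}(v\cdot\nabla v)\cdot U\dd x\Big|\le\eps\|\nabla v\|_2^2
\quad\text{for all solenoidal $v$ with $v|_{\Gamma_t}=0$},
\end{equation}
where $\eps>0$ is arbitrary, and an \textit{a priori} bound follows from the
energy balance. Otherwise \eqref{eq:LH} is false in general, see
Takeshita~\cite{Takeshita} and Remark~\ref{rem:Gavrilov}.

For steady flows, solvability with arbitrary fluxes is known as Leray's
problem~\cite{Leray}. Korobkov, Pileckas and Russo solved it in bounded plane
and axisymmetric domains~\cite{KPR15} and in axisymmetric exterior
domains~\cite{KPR18}; see Zhang~\cite{Zhang} for Lipschitz domains and rough
data. The proofs in \cite{KPR15,KPR18} rest on Bernoulli's law and on an
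elliptic equation for the total head pressure. Neither tool is available for
time-dependent flows.

Time-periodic weak solutions go back to Prodi~\cite{Prodi} and
Yudovich~\cite{Yudovich}. Moving boundaries were treated by
Morimoto~\cite{Morimoto71}, Miyakawa and Teramoto~\cite{MT} and, in exterior
domains, by Salvi~\cite{Salvi}. Galdi and Silvestre~\cite{GS} considered a
rigid body in arbitrary periodic motion. Large fluxes are not covered by these
works. Morimoto~\cite{Morimoto09} admitted them in plane domains with a line of
symmetry that meets every boundary component, where a version of \eqref{eq:LH}
survives; see also Kobayashi~\cite{Kobayashi}. In three dimensions,
Okabe~\cite{Okabe} and, for moving domains, Kanno, Okabe and
Ushikoshi~\cite{KOU} allow for large boundary data, provided that the harmonic
part of the extension, which carries the fluxes, is small. For the exterior
problem \eqref{eq:NS}, Eiter and Shibata~\cite{ES} constructed strong
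time-periodic solutions with pointwise decay when the deformation and the data
are small. Farwig and Tsuda~\cite{FT} treated small volume-preserving
deformations that need not be localized. We know of no three-dimensional result
that gives time-periodic solutions for general data with large fluxes.

We remove all size restrictions for axisymmetric configurations.
Theorem~\ref{thm:main} provides a time-periodic weak solution of \eqref{eq:NS}
for any number of bodies of spherical or toroidal type, any smooth periodic
deformation, any $\kappa$, and any axisymmetric $f$ and $h$. In a bounded domain
the only condition is the necessary one, $\sum_jF_j=0$. There we also show that
all axisymmetric solutions enter a fixed ball of $L^2$
(Theorem~\ref{thm:absorbing}). A continuous symmetry is not essential: for given
fluxes, dihedral symmetry of sufficiently high order is enough
(Theorem~\ref{thm:dihedral}). We do not settle the problem without symmetry.
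Unlike~\cite{ES}, we make no claim on uniqueness, regularity or pointwise decay.

The energy balance for $v=u-U$ bounds the dissipation by a large multiple of
the local kinetic energy. We prove the converse inequality with an arbitrarily
small constant,
\begin{equation}\label{eq:intro.key}
\int_0^T\!\!\int_{B_\rho}|v|^2\dd x\dd t\le\eps\int_0^T\|\nabla v\|_2^2\dd t+C_{\eps,\rho}.
\end{equation}
This is false for general vector fields, but it holds for periodic
axisymmetric solutions. As in Leray's argument by contradiction~\cite{Leray},
a solution of large amplitude resembles an Euler flow. Here the Euler flow is
unsteady and lives on a fast time scale. It has no swirl, because $ru_\theta$
obeys a maximum principle whose bound does not grow with the amplitude. It also
vanishes on the boundary, so that no vorticity passes through the wall. For
smooth decaying swirl-free Euler flows $w$ in $\R^3$ with vorticity
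$\omega e_\theta$, one has
\begin{equation}\label{eq:moment}
\frac{\mathrm d}{\mathrm dt}\int_{\R^3}z\,\frac\omega r\dd x
=\int_{\R^3}\frac{w_r^2}{r^2}\dd x+\pi\int_\R w_z(0,z)^2\dd z .
\end{equation}
Hence such a flow cannot keep its energy in a bounded region for a long time.

Identities of the type \eqref{eq:moment} are known. They were used by Chae and
Imanuvilov~\cite{CI} for vortex-sheet data, by Jiu and Xin~\cite{JX} for steady
flows, and by Choi and Jeong~\cite{CJ} and Egamberganov and Yao~\cite{EY} for
vortex stretching. For unsteady flows, these arguments require $\omega/r$ to be
integrable. We only control $\omega$ in $L^2$, on average in time. The moment in
\eqref{eq:moment} is then undefined, and vorticity might be absorbed or emitted
at the axis. We therefore truncate $\omega/r$ at a level $M$, using the
renormalization of DiPerna and Lions~\cite{DL}. The main new point is that the
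truncation almost preserves the sign in \eqref{eq:moment}: the interaction
between the truncated vorticity and the remainder is small for most levels $M$
(Lemma~\ref{lem:interaction}). A stopping-time decomposition of the period then
leads to \eqref{eq:intro.key}.

Section~\ref{sec:notation} fixes the notation, and
Section~\ref{sec:formulation} describes the moving domains and the weak
formulation. The results are stated in Section~\ref{sec:results}. In
Section~\ref{sec:Euler} we study the Euler problem and derive
\eqref{eq:intro.key}. The theorems on \eqref{eq:NS} are proved in
Section~\ref{sec:nonlin}.

\section{Notation}\label{sec:notation}

We set $\T=\R/T\mathbb Z$ and $B_R=\{x\in\R^3\mid|x|<R\}$. The norms of
$L^q(\R^3)$ and $L^2(B_R)$ are $\|\cdot\|_q$ and $\|\cdot\|_{2,R}$, and
$(\cdot,\cdot)$ is the integral over $\R^3$ of a scalar product. Cylindrical
coordinates are $(r,\theta,z)$, and $\mathcal A=\{r=0\}$ is the axis. The symbol
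$\iint\cdots\dd r\dd z$ stands for an integral over the half-plane $r>0$. We fix
an even function $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$
on $[-1,1]$, and we write $\chi_L(s)=\chi(s/L)$.

Let $\G_\infty$ be the group of rotations about $\mathcal A$. For
$m\in\mathbb N$, let $\G_m$ be generated by the rotation through $2\pi/m$ and
the reflection $x_2\mapsto-x_2$. A vector field is \emph{$\G$-invariant} if
$v(Sx)=Sv(x)$ for all $S\in\G$. \emph{Axisymmetric} means
$\G_\infty$-invariant, and \emph{swirl-free} means that in addition
$v_\theta=0$. We put $Pv=\bar v_re_r+\bar v_ze_z$, where the bar denotes the mean
in $\theta$, and
\[
V=\{v\in L^6(\R^3)^3\mid\nabla v\in L^2(\R^3),\ \dv v=0\},\qquad V_0=PV,
\]
with norm $\|\nabla v\|_2$. For $v\in V$ we have
\[
\|v\|_6+\big\||x|^{-1}v\big\|_2\le C\|\nabla v\|_2,\qquad
\|\nabla v\|_2=\|\curl v\|_2 .
\]
If $v\in V$ is $\G_m$-invariant, its cylindrical components have period $2\pi/m$
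in $\theta$, and $\bar v_\theta=0$. Poincar\'e's inequality on circles gives
\begin{equation}\label{eq:mfold}
\|v-Pv\|_{2,R}\le C_R\,m^{-1}\|\nabla v\|_2 .
\end{equation}

For $v\in V_0$ we have $\curl v=\omega[v]e_\theta$ with
$\omega[v]=\pd_zv_r-\pd_rv_z$, and $|v_r|/r\le|\nabla v|$. Conversely, every
axisymmetric scalar $\omega\in L^2(\R^3)$ equals $\omega[v]$ for exactly one
$v\in V_0$, and the Biot--Savart law yields
\begin{equation}\label{eq:BS}
|v(x)|\le C\int_{\R^3}\frac{|\omega(y)|}{|x-y|^2}\dd y .
\end{equation}
If $\omega$ is locally bounded, then $v\in W^{1,q}_{\rm loc}(\R^3)$ for all
$q<\infty$.

\section{Formulation on a reference domain}\label{sec:formulation}

Let $\Omega\subset\R^3$ be a bounded or exterior domain with smooth compact
boundary $\Gamma\subset B_b$. Let $\Phi\colon\R^3\times\T\to\R^3$ be smooth, and
assume that each $\Phi_t=\Phi(\cdot,t)$ is a diffeomorphism that equals the
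identity outside $B_b$. We call $\Omega_t=\Phi_t(\Omega)$ a \emph{periodic
family} and set $\Gamma_t=\Phi_t(\Gamma)$. The family is \emph{$\G$-symmetric}
if $\Omega$ is $\G$-invariant and $\Phi_t$ commutes with $\G$, and it is
\emph{axisymmetric} if this holds for $\G_\infty$. We do not assume that $\Phi_t$
is close to the identity or preserves volume. The data always satisfy
\begin{equation}\label{eq:data}
\begin{gathered}
f\in L^2(\R^3\times\T)^3\text{ vanishes outside }B_b\times\T,\\
h\text{ is smooth and $T$-periodic},\qquad
\textstyle\sum_jF_j\equiv0\ \text{ if $\Omega$ is bounded.}
\end{gathered}
\end{equation}
As in \cite{MT}, vector fields are transported by the Piola transform
\[
(\Pi_t\psi)(\Phi_t(y))=\frac{D\Phi_t(y)\psi(y)}{\det D\Phi_t(y)}.
\]
It preserves solenoidality and the flux through each boundary component. For a
$\G$-symmetric family it commutes with the action of $\G$.

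\begin{lem}\label{lem:ext}
Assume \eqref{eq:data}.
\begin{enumerate}
\item[\rm(i)] There is a $T$-periodic Lipschitz field $U$ on
$\{(x,t)\mid x\in\overline{\Omega_t}\}$, smooth for $|x|<b$, such that
$\dv U=0$ and $U=h$ on $\Gamma_t$. If $\Omega$ is exterior, then
$U=q(t)x/|x|^3$ for $|x|\ge b$, with $q$ smooth.
\item[\rm(ii)] If all $F_j$ vanish identically and $\eps>0$, one can choose $U$
with $q=0$ and $\||U(t)|v\|_2\le\eps\|\nabla v\|_2$ for all $t$ and all $v\in V$
that vanish outside $\Omega_t$.
\end{enumerate}
If the sets $\Omega_t$ and the field $h$ are $\G$-invariant, $U$ can be taken
$\G$-invariant. If they are axisymmetric and $h$ is swirl-free, $U$ can be taken
swirl-free.
\end{lem}

\begin{proof}
Put $\hat h=\Pi_t^{-1}h$. For (i), solve the steady Stokes problem in
$\Omega\cap B_b$ with boundary values $\hat h$ on $\Gamma$. In the exterior case,
prescribe $q(t)y/|y|^3$ on $\pd B_b$, where $q(t)$ makes the total flux zero, and
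continue the solution by this field. The construction is linear, hence smooth in
$t$, and we apply $\Pi_t$ to the result.

Part (ii) is Hopf's construction, see \cite{Galdi,MT}. Since $\hat h\cdot n$ has
mean zero on each component of $\Gamma$, it is the surface curl of a tangential
field. Extending this field with a suitable normal derivative, we obtain $A$,
smooth in $(y,t)$, with $\curl A=\hat h$ on $\Gamma$. Let $d=\dist(\cdot,\Gamma)$,
and let $\zeta_\delta$ be a cut-off function that equals $1$ near $\Gamma$,
vanishes for $d\geq\delta$, and satisfies $|\nabla\zeta_\delta|\le\delta/d$. Then
$|\curl(\zeta_\delta A)|\le C\delta/d$. By Hardy's inequality,
$U=\Pi_t\curl(\zeta_\delta A)$ has the required property for small $\delta$.

The last assertions follow by averaging over the group, respectively over all
rotations and reflections that fix $\mathcal A$ pointwise.
\end{proof}

Fix such an extension $U$. For $v,\varphi\in V$ we set
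\begin{align*}
a_t(v,\varphi)&=\int_{\Omega_t}\nu\nabla v:\nabla\varphi
+\big((U-\kappa e_z)\cdot\nabla v+v\cdot\nabla U\big)\cdot\varphi\dd x,\\
\langle g(t),\varphi\rangle&=\int_{\Omega_t}
\big(f-\pd_tU+\nabla\Theta-(U-\kappa e_z)\cdot\nabla U\big)\cdot\varphi
-\nu\nabla U:\nabla\varphi\dd x,
\end{align*}
where $\varphi$ has bounded support in the first line. Here $\Theta=0$ if
$\Omega$ is bounded, and $\Theta=-q'(t)(1-\chi_b(|x|))/|x|$ otherwise. The term
$\nabla\Theta$ does not contribute when $\varphi$ has bounded support, and
$\pd_tU-\nabla\Theta$ vanishes for $|x|\ge2b$. Since
$|\nabla U|\le C(1+|x|)^{-3}$, we have $g\in L^2(\T;V')$.

\begin{dfn}\label{def:weak}
Let $I$ be $\T$ or an open interval. We call $u=U+v$ a \emph{weak solution} of
\eqref{eq:NS} on $I$ if $v\in L^2_{\rm loc}(I;V)$, if $v(t)$ vanishes outside
$\Omega_t$ for almost all $t$, and if
\begin{equation}\label{eq:weak}
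\int_I-(v,\pd_t\varphi)+(v\cdot\nabla v,\varphi)+a_t(v,\varphi)\dd t
=\int_I\langle g,\varphi\rangle\dd t
\end{equation}
for all smooth solenoidal $\varphi$ with compact support in
$\{(x,t)\mid t\in I,\ x\in\Omega_t\}$. If $\Omega$ is bounded, we say that $u$
satisfies the \emph{energy inequality} if $v\in L^\infty_{\rm loc}(I;L^2)$ and
\begin{equation}\label{eq:energy}
\frac12\frac{\mathrm d}{\mathrm dt}\|v\|_2^2+\nu\|\nabla v\|_2^2+(v\cdot\nabla U,v)
\le\langle g,v\rangle\quad\text{in }\mathcal D'(I).
\end{equation}
\end{dfn}

Thus $u$ solves \eqref{eq:NS} in the sense of distributions and has the trace
$h$. The condition at infinity is expressed by $u(t)\in L^6(\Omega_t)$. In
exterior domains this corresponds to the class used in \cite{GS}.

We shall need two compactness statements. The first is a form of Ehrling's
lemma.

\begin{lem}\label{lem:Ehrling}
Let $X$ be $V$ or $V_0$, and let $p_1,p_2,\dots$ be continuous seminorms on $X$
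whose only common zero is $0$. For all $R,\eps>0$ there is $n$ such that
\[
\|v\|_{2,R}^2\le\eps\|\nabla v\|_2^2+n\sum_{j\le n}p_j(v)^2\qquad(v\in X).
\]
\end{lem}

\begin{proof}
Otherwise there are $v_n$ with $\|v_n\|_{2,R}=1$, $\|\nabla v_n\|_2^2\le1/\eps$
and $p_j(v_n)\to0$ for each $j$. A weak limit point $v$ satisfies
$\|v\|_{2,R}=1$ by Rellich's theorem, but $p_j(v)=0$ for all $j$.
\end{proof}

Let $O$ be $\Omega$, or $\Omega\cap B_R$ with $R>b$, and let $O_t=\Phi_t(O)$.
Choose solenoidal fields $\psi_1,\psi_2,\ldots\in C_c^\infty(O)^3$ such that
every solenoidal field in $C_c^\infty(O)^3$ is an $H^1$-limit of fields $\psi_j$
with supports in a common compact subset of $O$.

\begin{lem}\label{lem:compact}
Let $I$ be a bounded interval and let $(v_k)$ be bounded in $L^2(I;V)$. Assume
that for each $j$ we have $\int_I\|v_k\|^2_{L^2(B_j\setminus O_t)}\dd t\to0$, and
that the functions $t\mapsto(v_k(t),\Pi_t\psi_j)$ are bounded in $BV(I)$ for
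large $k$. Then a subsequence of $(v_k)$ converges in $L^2(I;L^2(B_\rho))$ for
every $\rho>0$.
\end{lem}

\begin{proof}
Put $p_j^t(v)=\|v\|_{L^2(B_j\setminus O_t)}+|(v,\Pi_t\psi_j)|$. If $p_j^t(v)=0$
for all $j$, then $\curl v=0$ almost everywhere in $O_t$ and in its complement,
so $v=0$. Thus Lemma~\ref{lem:Ehrling} applies for each $t\in\overline I$. By
H\"older's and Sobolev's inequalities,
$|p_j^s(v)-p_j^t(v)|\le o(1)\|\nabla v\|_2$ as $s\to t$. Since $\overline I$ is
compact, for given $\rho$ and $\eps$ there is one $n$ with
\[
\|v\|_{2,\rho}^2\le2\eps\|\nabla v\|_2^2+2n\sum_{j\le n}p_j^t(v)^2
\qquad(v\in V,\ t\in\overline I).
\]
By Helly's theorem, along a subsequence all the functions $(v_k,\Pi_t\psi_j)$
converge in $L^2(I)$. Apply the inequality to $v_k-v_l$ and integrate over $I$.
\end{proof}

\section{Main results}\label{sec:results}

\subsection{Solutions to the nonlinear problem}

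Throughout, $\nu,T>0$ and $\kappa\in\R$ are arbitrary. For axisymmetric data,
$U$ denotes an axisymmetric extension from Lemma~\ref{lem:ext}(i).

\begin{thm}\label{thm:main}
Let $(\Omega_t)$ be an axisymmetric periodic family of exterior or bounded
domains, and let $f$ and $h$ be axisymmetric and satisfy \eqref{eq:data}. Then
\eqref{eq:NS} has an axisymmetric weak solution $u=U+v$ on $\T$, and
\begin{equation}\label{eq:energy.mean}
\int_\T\nu\|\nabla v\|_2^2+(v\cdot\nabla U,v)\dd t\le\int_\T\langle g,v\rangle\dd t .
\end{equation}
If $\Omega$ is bounded, $u$ satisfies the energy inequality. If $f$ and $h$ are
swirl-free, $u$ can be taken swirl-free.
\end{thm}

In a bounded domain, the estimate behind this theorem holds for every
axisymmetric solution of the initial-value problem.

\begin{thm}\label{thm:absorbing}
In the situation of Theorem~\ref{thm:main}, let $\Omega$ be bounded. There is a
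constant $K_*$, depending only on $\nu$, $\kappa$, $(\Omega_t)$, $f$ and $U$,
such that every axisymmetric weak solution on $(0,\infty)$ that satisfies the
energy inequality obeys
\[
\lim_{t_0\to\infty}\ \esssup_{t>t_0}\|u(t)\|_{L^2(\Omega_t)}\le K_* .
\]
\end{thm}

The next result concerns flows without a continuous symmetry. We prescribe the
fluxes by means of a swirl-free field $U^0$. By Lemma~\ref{lem:ext}(i), all
smooth periodic functions $F_j$ compatible with \eqref{eq:data} arise in this
way.

\begin{thm}\label{thm:dihedral}
Let $(\Omega_t)$ be an axisymmetric periodic family, and let $U^0$ be a
swirl-free field as in Lemma~\ref{lem:ext}(i). There are $m_0\in\mathbb N$ and
$\delta>0$, depending only on $\nu$, $(\Omega_t)$ and $U^0$, with the following
property. Let $m\ge m_0$, and let $(\Omega_t')$ be a $\G_m$-symmetric periodic
family with
\[
\{x\in\Omega_t\mid\dist(x,\Gamma_t)>\delta\}\subset\Omega_t'\subset\Omega_t .
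\]
Let $f$ and $h$ be $\G_m$-invariant data for $(\Omega_t')$ that satisfy
\eqref{eq:data}. Assume that $h$ and $U^0$ have the same flux through each
component of $\pd\Omega_t'$ for all $t$. Then \eqref{eq:NS} in $\Omega'_t$ has a
$\G_m$-invariant weak solution on $\T$.
\end{thm}

Apart from the fluxes, $m_0$ and $\delta$ do not depend on $f$, $h$ or $\kappa$.

\begin{remark}
No-slip conditions correspond to $h=(\pd_t\Phi_t)\circ\Phi_t^{-1}+\kappa e_z$,
which is axisymmetric whenever the family is. Theorem~\ref{thm:main} thus covers
bodies that pulsate, change shape, spin about the axis and move along it, with
any amplitude and at any Reynolds number.
\end{remark}

\subsection{The associated Euler problem}

The theorems above rest on two estimates. The first says that a swirl-free
Euler flow that vanishes on the boundary has little local energy on long time
intervals, compared with its mean Dirichlet integral.

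\begin{thm}\label{thm:Euler}
For all $\rho,\eps>0$ there is $\tau_0$ such that the following holds for
$\tau\ge\tau_0$. Let $O$ be an axisymmetric domain with smooth compact boundary,
and let $I=(-\tau,\tau)$. Let $w\in L^2(I;V_0)$ vanish outside $O$ and satisfy
\begin{equation}\label{eq:Euler}
\int_I(w,\pd_s\varphi)+(w\otimes w,\nabla\varphi)\dd s=0
\end{equation}
for all solenoidal $\varphi\in C_c^\infty(O\times I)^3$. If
$\int_I\|\nabla w\|_2^2\dd s\le3\tau$, then
\[
\int_{-\tau/2}^{\tau/2}\|w\|_{2,\rho}^2\dd s\le\eps\tau .
\]
\end{thm}

The second estimate is the precise form of \eqref{eq:intro.key}. It applies to
any field that solves the Euler equations up to terms of lower order in the
amplitude.

\begin{thm}\label{thm:key}
Let $(\Omega_t)$ be an axisymmetric periodic family and $\rho,\eps>0$. There is
$N\ge1$, depending only on $(\Omega_t)$, $\rho$ and $\eps$, with the following
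property. Let $J=(t_0-T,t_0+2T)$, let $v\in L^2(J;V)$ vanish outside $\Omega_t$,
and let $\gamma\in L^2(J)$ with $\gamma\ge1$. Assume that
\begin{equation}\label{eq:almostEuler}
\Big|\int_J(v,\pd_t\varphi)+(v\otimes v,\nabla\varphi)\dd t\Big|
\le\int_J\gamma\,(\|\nabla v\|_2+\gamma)\,\|\varphi\|_{H^1}\dd t
\end{equation}
for all smooth solenoidal $\varphi$ with compact support in
\[
\{(x,t)\mid t\in J,\ x\in\Omega_t\cap B_N,\ \dist(x,\Gamma_t)>1/N\}.
\]
Then
\begin{equation}\label{eq:key}
\int_{t_0}^{t_0+T}\|v\|_{2,\rho}^2\dd t\le\eps\int_J\|\nabla v\|_2^2\dd t
+N\int_J\big(\|r(v-Pv)\|_{2,N}^2+\gamma^2\big)\dd t .
\end{equation}
\end{thm}

\begin{remark}\label{rem:Gavrilov}
Gavrilov~\cite{Gavrilov} constructed a smooth axisymmetric steady Euler flow $w$
with swirl that is supported in a toroidal shell. Its pressure $\tilde p$ takes
different constant values on the two sides of the shell. Hence
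Theorem~\ref{thm:Euler} is false for flows with swirl. Now place a toroidal body
in the region enclosed by the shell. For every solenoidal $U$ with flux $F$
through the surface of the body,
\[
(w\cdot\nabla w,U)=-(\nabla\tilde p,U)=cF,
\]
where $c\ne0$ does not depend on $U$. So for large fluxes no extension satisfies
\eqref{eq:LH} with $\eps\le\nu$, even if only axisymmetric fields $v$ are
considered.
\end{remark}

\section{The swirl-free Euler problem}\label{sec:Euler}

In the first three subsections, $w$ is as in Theorem~\ref{thm:Euler}. We write
\[
\omega=\omega[w],\qquad\eta=\omega/r,\qquad
\eta_M=\max\{-M,\min\{\eta,M\}\}\quad(M>0).
\]
We split $w=w^\flat+w^\sharp$, where $w^\flat,w^\sharp\in V_0$ have the
vorticities $\omega^\flat=r\eta_M$ and $\omega^\sharp=\omega-r\eta_M$. Then
\[
|\omega^\flat|\le\min\{|\omega|,Mr\},\qquad
|\omega^\sharp|\le|\omega|\,1_{\{|\omega|>Mr\}},\qquad
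\|\nabla w^\flat\|_2\le\|\omega\|_2=\|\nabla w\|_2 .
\]

\subsection{Transport of the truncated vorticity}

\begin{lem}\label{lem:transport}
In the sense of distributions,
\begin{align}
\pd_s\eta+\dv(\eta w)&=0\quad\text{in }(\R^3\setminus\mathcal A)\times I,\label{eq:tr1}\\
\pd_s\eta_M+\dv(\eta_Mw)&=0\quad\text{in }\R^3\times I.\label{eq:tr2}
\end{align}
\end{lem}

\begin{proof}
By symmetry, it suffices to use axisymmetric test functions $\phi$. Let first
$\phi$ be supported in $(O\setminus\mathcal A)\times I$, and insert
$\varphi=\curl(\phi e_\theta/r)=r^{-1}\nabla\phi\times e_\theta$ in
\eqref{eq:Euler}. Since $w\cdot\nabla w=\omega e_\theta\times w+\nabla|w|^2/2$,
we obtain
\[
\int_I\int_{\R^3}\eta\,(\pd_s\phi+w\cdot\nabla\phi)\dd x\dd s=0 .
\]
If $\phi$ is only supported away from $\mathcal A$, we multiply it by
$1-\chi_\delta(\dist(x,\R^3\setminus O))$. Let
$\Sigma_\delta=\{x\in O\mid\dist(x,\pd O)<2\delta\}$. As $w$ vanishes outside
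$O$, we have $\|w\|_{L^2(\Sigma_\delta)}\le C\delta\|\nabla w\|_2$. The term
containing the gradient of the cut-off is therefore bounded by
\[
C\int_I\|\omega\|_{L^2(\Sigma_\delta)}\|\nabla w\|_2\dd s,
\]
which tends to $0$ as $\delta\to0$. Since $\eta=0$ outside $O$, this proves
\eqref{eq:tr1}.

Away from the axis, $\eta\in L^2(I;L^2_{\rm loc})$ and
$w\in L^2(I;H^1_{\rm loc})$. Let $\eta^\delta$ be a spatial mollification of
$\eta$. We use the commutator lemma \cite[Lemma II.1]{DL}. For fixed $s$, it
states that $w\cdot\nabla\eta^\delta-(\dv(\eta w))^\delta$ tends to $0$ in
$L^1_{\rm loc}$, and that its local $L^1$ norm is bounded by a constant times the
product of local $L^2$ norms of $\nabla w$ and $\eta$. By dominated convergence,
$\pd_s\eta^\delta+w\cdot\nabla\eta^\delta\to0$ in
$L^1_{\rm loc}((\R^3\setminus\mathcal A)\times I)$. The chain rule for the
truncation now gives \eqref{eq:tr2} away from $\mathcal A$.

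Finally, multiply a general test function $\phi$ by $1-\chi_\delta(r)$. Let
$D_\delta$ be the part of the spatial support of $\phi$ where $r<2\delta$. It has
measure $O(\delta^2)$, so the additional term is at most
\[
\frac{CM}\delta\int_I\int_{D_\delta}|w|\dd x\dd s
\le CM\int_I\|w\|_{L^2(D_\delta)}\dd s\to0 .\qedhere
\]
\end{proof}

\subsection{The Morawetz estimate}

We first show that the velocity induced by $\omega^\sharp$ hardly acts on
$\eta_M$, on average over $M$. At a fixed time, put
\[
Y_M=\int_{\{|\omega|>Mr\}}(Mr)^{1/2}|\omega|^{3/2}\dd x .
\]

\begin{lem}\label{lem:interaction}
With an absolute constant $C$,
\[
\int_{\R^3}|w^\sharp|\,|\eta_M|\dd x\le C\|\omega\|_2^{2/3}\,Y_M^{2/3},
\qquad\int_0^\infty Y_M\frac{\mathrm dM}M=2\|\omega\|_2^2 .
\]
\end{lem}

\begin{proof}
The identity follows from Fubini's theorem. Since
$|\eta_M|\le M^{1/3}(|\omega|/r)^{2/3}$, H\"older's inequality gives
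\[
\int_{\R^3}|w^\sharp||\eta_M|\dd x\le M^{1/3}\|\omega\|_2^{2/3}\|r^{-2/3}w^\sharp\|_{3/2}.
\]
Write $x=(x',z)$. By \eqref{eq:BS} and Young's inequality in the variable $z$,
\[
\|w^\sharp(x',\cdot)\|_{L^{3/2}(\R)}
\le C\int_{\R^2}\frac{\|\omega^\sharp(y',\cdot)\|_{L^{3/2}(\R)}}{|x'-y'|}\dd y' .
\]
The Stein--Weiss inequality \cite{SW} in $\R^2$ states that convolution with
$|x'|^{-1}$ satisfies
$\||x'|^{-\beta}(|\cdot|^{-1}*F)\|_{L^p}\le C\||x'|^\alpha F\|_{L^p}$ if
$1<p<\infty$, $\alpha+\beta=1$, $\alpha<2/p'$ and $\beta<2/p$. We take $p=3/2$,
$\alpha=1/3$ and $\beta=2/3$, and obtain
\[
M^{1/3}\|r^{-2/3}w^\sharp\|_{3/2}\le CM^{1/3}\|r^{1/3}\omega^\sharp\|_{3/2}\le CY_M^{2/3}.
\qedhere
\]
\end{proof}

The next lemma localizes the right-hand side of \eqref{eq:moment}. Let
\[
E_L=\{L\le r\le2L\}\cup\{L\le|z|\le2L\},\qquad
e_L=\int_{E_L}|\nabla w^\flat|^2+\frac{|w^\flat|^2}{|x|^2}\dd x .
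\]

\begin{lem}\label{lem:positive}
With an absolute constant $C$,
\[
\int_{\R^3}\chi_L(r)\chi_L(z)\,w^\flat_z\,\eta_M\dd x
\ge\int_{B_L}\frac{(w_r^\flat)^2}{r^2}\dd x-Ce_L .
\]
\end{lem}

\begin{proof}
Write $v=w^\flat$ and $c=\chi_L(r)\chi_L(z)$. Since $\omega^\flat$ is locally
bounded, $v\in W^{1,6}_{\rm loc}(\R^3)$. Hence $v$ is continuous and $v_r=0$ on
the axis. By H\"older's inequality, $v_r$ and $v_z$ belong to $H^1$ on bounded
subsets of the half-plane, with respect to $\mathrm dr\,\mathrm dz$. We may
therefore integrate by parts. Using $\pd_zv_z=-\pd_rv_r-v_r/r$, we get
\begin{align*}
\iint c\,v_z(\pd_zv_r-\pd_rv_z)\dd r\dd z
&=\iint c\,\frac{v_r^2}r\dd r\dd z+\frac12\int_\R(c\,v_z^2)(0,z)\dd z\\
&\quad+\iint\frac12\pd_rc\,(v_z^2-v_r^2)-\pd_zc\,v_rv_z\dd r\dd z .
\end{align*}
Multiplied by $2\pi$, the left-hand side is the integral in the statement. The
term on the axis is nonnegative. The support of $\nabla c$ lies in
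$E_L\cap B_{3L}$, and $r\ge L$ on the support of $\pd_rc$. Thus the last
integral is bounded in absolute value by
\[
C\int_{E_L}\frac{|v|^2}{|x|^2}+\frac{|v_r|}r\,\frac{|v|}{|x|}\dd x\le Ce_L.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:Morawetz}
Let $L_0\ge1$, $n\in\mathbb N$ and $\tau\ge2^nL_0$. There is
$M\in[\tau^{9/8},\tau^{5/4}]$ such that
\[
\int_{-\tau/2}^{\tau/2}\int_{B_{L_0}}\frac{(w_r^\flat)^2}{r^2}\dd x\dd s
\le C\tau\Big(\frac1n+\frac1{(\log\tau)^{2/3}}\Big)+C'\tau^{15/16}.
\]
Here $C$ is absolute, and $C'$ depends only on $n$ and $L_0$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:interaction} and $\int_I\|\omega\|_2^2\dd s\le3\tau$, there is
$M\in[\tau^{9/8},\tau^{5/4}]$ with $\int_IY_M\dd s\le48\tau/\log\tau$. For this
$M$, the same lemma and H\"older's inequality in time give
\begin{equation}\label{eq:M1}
\int_I\int_{\R^3}|w^\sharp||\eta_M|\dd x\dd s\le C\tau(\log\tau)^{-2/3}.
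\end{equation}
The sets $E_L$ with $L=2L_0,4L_0,\dots,2^nL_0$ have bounded overlap. By Hardy's
inequality, one of these values of $L$ satisfies
\begin{equation}\label{eq:M2}
\int_Ie_L\dd s\le C\tau/n .
\end{equation}

Let $X(s)=\int_0^s\chi$, and define
\[
\zeta(z)=L\big(X(z/L)-X(z/\tau)\big),\qquad\Psi(x)=\chi_L(r)\zeta(z).
\]
Since $L\le\tau$, the smooth function $\Psi$ is supported in the cylinder
$Z=\{r\le2L,\ |z|\le2\tau\}$. It satisfies $|\Psi|\le CL$ and $|\nabla\Psi|\le C$.
We have
\[
w\cdot\nabla\Psi=\chi_L(r)\chi_L(z)w_z^\flat+\chi_L'(r)\zeta w_r^\flat
-\frac L\tau\chi_L(r)\chi_\tau(z)w_z^\flat+w^\sharp\cdot\nabla\Psi .
\]
We test \eqref{eq:tr2} with $\chi(2s/\tau)\Psi(x)$. The first term above is
estimated from below by Lemma~\ref{lem:positive}. The second contributes at most
$C\int_{E_L}r^{-1}|w_r^\flat||\omega^\flat|\dd x\le Ce_L$ at each time. The time
derivative of the test function is bounded by $CL/\tau$. Therefore
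\begin{equation}\label{eq:M3}
\begin{aligned}
\int_{-\tau/2}^{\tau/2}\int_{B_L}\frac{(w_r^\flat)^2}{r^2}\dd x\dd s
&\le C\int_Ie_L\dd s+C\int_I\int_{\R^3}|w^\sharp||\eta_M|\dd x\dd s\\
&\quad+\frac{CL}\tau\int_I\int_Z(1+|w^\flat|)|\eta_M|\dd x\dd s .
\end{aligned}
\end{equation}
For the last term we use $|\eta_M|\le M^{1/4}(|\omega|/r)^{3/4}$ and H\"older's
inequality:
\[
\|\eta_M\|_{L^{6/5}(Z)}\le M^{1/4}\|\omega\|_2^{3/4}
\Big(\int_Zr^{-18/11}\dd x\Big)^{11/24}
\le C_LM^{1/4}\tau^{11/24}\|\omega\|_2^{3/4}.
\]
Also, $\|1+|w^\flat|\|_{L^6(Z)}\le C_L\tau^{1/6}+C\|\omega\|_2$. Since
$\int_I\|\omega\|_2^a\dd s\le C\tau$ for $0\le a\le2$, the last term in
\eqref{eq:M3} is at most $C_LM^{1/4}\tau^{5/8}\le C_L\tau^{15/16}$. Together with
\eqref{eq:M1} and \eqref{eq:M2}, this proves the claim.
\end{proof}

\subsection{The local energy}

\begin{proof}[Proof of Theorem~\ref{thm:Euler}]
Let $\phi_1,\phi_2,\ldots\in C_c^\infty(\R^3\setminus\mathcal A)$ be dense among
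the axisymmetric functions in $L^2(\R^3)$. Lemma~\ref{lem:Ehrling} gives $n_1$
such that
\begin{equation}\label{eq:E1}
\|v\|_{2,\rho}^2\le\frac\eps{12}\|\nabla v\|_2^2+n_1\sum_{j\le n_1}(\omega[v],\phi_j)^2
\qquad(v\in V_0).
\end{equation}
As $(\omega[v],\phi_j)=(v,\curl(\phi_je_\theta))$, the sum is bounded by
$C\|v\|_{2,R}^2$ for some $R$. If $v\in V_0$ and $v_r=0$, then $\pd_zv_z=0$, and
so $v=0$. We can therefore apply Lemma~\ref{lem:Ehrling} again, with
$p_j(v)=\|v_r\|_{2,j}$. This gives $L_0\geq1$ and $C_1$ such that
\begin{equation}\label{eq:E2}
n_1\sum_{j\le n_1}(\omega[v],\phi_j)^2\le\frac\eps{12}\|\nabla v\|_2^2
+C_1\int_{B_{L_0}}\frac{v_r^2}{r^2}\dd x\qquad(v\in V_0).
\end{equation}
The numbers $n_1$, $L_0$ and $C_1$ depend only on $\rho$ and $\eps$, as do the
constants $C$ below.

Take $M$ from Proposition~\ref{prop:Morawetz}. For $j\le n_1$ put
$\alpha_j=(\omega,\phi_j)$, and define $\alpha_j^\flat$ and $\alpha_j^\sharp$ in
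the same way with $\omega^\flat$ and $\omega^\sharp$. By \eqref{eq:tr1},
\[
|\alpha_j'|=|(\eta w,\nabla(r\phi_j))|\le C\|\omega\|_2^2,\qquad
|\alpha_j|\le C\|\omega\|_2,
\]
so $\sup_I|\alpha_j|\le C\tau$. Moreover,
$|\omega^\sharp|\le\omega^2/(Mr)$ implies
$|\alpha_j^\sharp|\le C\|\omega\|_2^2/M$. Hence
\[
\int_I|\alpha_j||\alpha_j^\sharp|\dd s\le C\tau^2/M\le C\tau^{7/8}.
\]
Now apply \eqref{eq:E1} to $w$, use
$\alpha_j^2\le(\alpha_j^\flat)^2+2|\alpha_j||\alpha_j^\sharp|$, and apply
\eqref{eq:E2} to $w^\flat$. With Proposition~\ref{prop:Morawetz} we obtain
\[
\frac1\tau\int_{-\tau/2}^{\tau/2}\|w\|_{2,\rho}^2\dd s
\le\frac\eps2+C\Big(\frac1n+\frac1{(\log\tau)^{2/3}}+\tau^{-1/8}\Big)+C_1C'\tau^{-1/16}.
\]
We choose first $n$ and then $\tau_0$ so large that the right-hand side is at
most $\eps$.
\end{proof}

\subsection{Approximate Euler flows in a moving domain}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
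Let $\eps_1=\min\{\eps,1\}/96$, and fix $\tau=\tau_0(\rho,\eps_1)$ from
Theorem~\ref{thm:Euler}. Put
\[
d(t)=\|\nabla v\|_2^2+N\big(\|r(v-Pv)\|_{2,N}^2+\gamma^2\big),
\]
so that $d\ge N$.

\emph{Step 1: one time window.} We claim that for all sufficiently large $N$,
every $v$ as in the theorem and every interval $(t_*-\ell,t_*+\ell)\subset J$
satisfy
\begin{equation}\label{eq:window}
\int_{t_*-\ell}^{t_*+\ell}d\dd t\le\frac{3\tau^2}\ell
\quad\Longrightarrow\quad
\int_{t_*-\ell/2}^{t_*+\ell/2}\|v\|_{2,\rho}^2\dd t\le\frac{2\eps_1\tau^2}\ell .
\end{equation}
Otherwise there are counterexamples $v_k,\gamma_k,t_k,\ell_k$ with
$N_k\to\infty$. From $2N_k\ell_k\le3\tau^2/\ell_k$ we get $\ell_k\to0$. We may
assume that $t_k\to t_\infty$ in $\T$. Let $\Lambda_k=\tau/\ell_k$, and for
$s\in I=(-\tau,\tau)$ set
\[
w_k(s)=\Lambda_k^{-1}v_k(t_k+s/\Lambda_k),\qquad
\tilde\gamma_k(s)=\Lambda_k^{-1}\gamma_k(t_k+s/\Lambda_k).
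\]
Then
\begin{gather}
\int_I\|\nabla w_k\|_2^2+N_k\big(\|r(w_k-Pw_k)\|_{2,N_k}^2+\tilde\gamma_k^2\big)\dd s\le3\tau,
\label{eq:scaled}\\
\int_{-\tau/2}^{\tau/2}\|w_k\|_{2,\rho}^2\dd s>2\eps_1\tau .\label{eq:lower}
\end{gather}
Let $O=\Omega_{t_\infty}$. Inequality \eqref{eq:almostEuler} is invariant under
this scaling. For each compact set $K\subset O$ and all large $k$, it therefore
holds on $I$ for $w_k$ and $\tilde\gamma_k$, with all solenoidal test fields
supported in $K\times I$. By \eqref{eq:scaled}, the factor
$\tilde\gamma_k(\|\nabla w_k\|_2+\tilde\gamma_k)$ tends to $0$ in $L^1(I)$. In
particular, for each solenoidal $\psi\in C_c^\infty(O)^3$ the functions
$(w_k,\psi)$ are bounded in $BV(I)$ for large $k$.

Outside $O$, the field $w_k(s)$ is supported in a set whose measure tends to $0$
uniformly in $s$. By Sobolev's inequality, $w_k\to0$ in
$L^2((\R^3\setminus O)\times I)$. Lemma~\ref{lem:compact}, applied to the
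constant family $O$, shows that a subsequence converges to some $w$ strongly in
$L^2(I;L^2_{\rm loc})$ and weakly in $L^2(I;V)$. The limit vanishes outside $O$
and satisfies \eqref{eq:Euler}. By \eqref{eq:scaled}, $w=Pw$ and
$\int_I\|\nabla w\|_2^2\dd s\le3\tau$. Now \eqref{eq:lower} contradicts
Theorem~\ref{thm:Euler}.

\emph{Step 2: decomposition of the period.} Fix $N\ge4\tau^2/T^2$ such that
\eqref{eq:window} holds. Starting at $t_0-T$, choose adjacent intervals
$J_1,J_2,\dots$ with
\[
|J_i|\int_{J_i}d\dd t=\tau^2 ,
\]
and stop as soon as the point $t_0+3T/2$ is covered. Since $d\ge N$, each $J_i$
exists and has length at most $T/2$, so it lies in $\overline J$. Only finitely
many intervals occur, because $|J_i|\ge\tau^2/\int_Jd\dd t$. Define
\[
\ell(t)=\tfrac12\min_i\big(|J_i|+\dist(t,J_i)\big).
\]
This function is bounded away from zero and Lipschitz with constant $1/2$, and
\begin{equation}\label{eq:ell}
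\int_\R\frac{\mathrm dt}{\ell(t)^2}\le\sum_i\frac{12}{|J_i|}\le\frac{12}{\tau^2}\int_Jd\dd t .
\end{equation}
Let $t\in[t_0,t_0+T]$. Then $\ell(t)\le T/4$, so the window
$(t-\ell(t),t+\ell(t))$ is covered by the $J_i$. Every $J_i$ that meets it has
$|J_i|>\ell(t)$, and hence at most three do. Thus the hypothesis of
\eqref{eq:window} holds with $t_*=t$ and $\ell=\ell(t)$.

Put $s_0=t_0$ and $s_{j+1}=s_j+\ell(s_j)/2$, as long as $s_j\le t_0+T$. On
$[s_j,s_{j+1}]$ we have $\ell\le\frac54\ell(s_j)$, so \eqref{eq:window} gives
\[
\int_{s_j}^{s_{j+1}}\|v\|_{2,\rho}^2\dd t\le\frac{2\eps_1\tau^2}{\ell(s_j)}
\le8\eps_1\tau^2\int_{s_j}^{s_{j+1}}\frac{\mathrm dt}{\ell(t)^2}.
\]
Summing over $j$ and using \eqref{eq:ell}, we find
$\int_{t_0}^{t_0+T}\|v\|_{2,\rho}^2\dd t\le96\eps_1\int_Jd\dd t$. This implies
\eqref{eq:key}.
\end{proof}

\section{Existence of solutions to the nonlinear problem}\label{sec:nonlin}

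Galerkin approximations of large amplitude need not be close to Euler flows, so
Theorem~\ref{thm:key} cannot be applied to them. We therefore first solve a
problem with a damping term that is switched on at large energy. Then we use
Theorem~\ref{thm:key} to show that the damping is never active.

Let $\G$ be $\G_\infty$ or $\G_m$, and let the family, $f$ and $U$ be
$\G$-symmetric. Put $O=\Omega$ if $\Omega$ is bounded, and $O=\Omega\cap B_R$ with
$R>b$ otherwise. Let $O_t=\Phi_t(O)$. The damped problem is
\begin{equation}\label{eq:damped}
\int_I-(v,\pd_t\varphi)+(v\cdot\nabla v,\varphi)+a_t(v,\varphi)+\sigma(t)(v,\varphi)\dd t
=\int_I\langle g,\varphi\rangle\dd t ,
\end{equation}
where $v$ and $\varphi$ are as in Definition~\ref{def:weak} with $O_t$ in place
of $\Omega_t$. Let $\sigma_*=\|\nabla U\|_\infty$, and let
$\vartheta(s)=\min\{(s-1)_+,1\}$.

\begin{lem}\label{lem:damped}
For every $K>0$ there is a $\G$-invariant $v\in L^\infty(\T;L^2)\cap L^2(\T;V)$
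that solves \eqref{eq:damped} on $\T$ with
$\sigma(t)=\sigma_*\vartheta(\|v(t)\|_2^2/K)$ and satisfies \eqref{eq:energy}.
\end{lem}

\begin{proof}
Let $X_n$ be the span of the $\G$-averages of the fields $\psi_1,\dots,\psi_n$
from Lemma~\ref{lem:compact}. We look for $v_n(t)\in\Pi_tX_n$ such that
\[
(\pd_tv_n+v_n\cdot\nabla v_n+\sigma_nv_n,\varphi)+a_t(v_n,\varphi)=\langle g,\varphi\rangle
\quad\text{for all }\varphi\in\Pi_tX_n,
\]
where $\sigma_n=\sigma_*\vartheta(y_n/K)$ and $y_n=\|v_n\|_2^2$. This is a
$T$-periodic system of ordinary differential equations. Its mass matrix is
invertible, and its right-hand side is locally Lipschitz in the unknowns. The
choice $\varphi=v_n$ gives
\begin{equation}\label{eq:Galerkin}
\tfrac12y_n'+\nu\|\nabla v_n\|_2^2+\sigma_ny_n+(v_n\cdot\nabla U,v_n)=\langle g,v_n\rangle .
\end{equation}
Since $\sigma_n=\sigma_*$ whenever $y_n\ge2K$, it follows that
\[
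y_n'+\nu\|\nabla v_n\|_2^2\le\nu^{-1}\|g\|_{V'}^2+4\sigma_*K .
\]
By Poincar\'e's inequality in $O_t$, we get $y_n(T)\le e^{-cT}y_n(0)+C$ with
$c,C>0$ independent of $n$. Brouwer's theorem yields periodic solutions $v_n$
that are bounded in $L^\infty(\T;L^2)\cap L^2(\T;V)$.

The equations show that $(v_n,\Pi_t\psi_j)$ is bounded in $BV$ for $n\ge j$.
Here we use that $v_n$ is invariant, so that $\psi_j$ may be replaced by its
average. By Lemma~\ref{lem:compact}, a subsequence converges strongly in
$L^2(\R^3\times\T)$, and we may assume that $\sigma_n\to\sigma$ almost
everywhere. We can now pass to the limit in \eqref{eq:damped} for
$\varphi=\sum_j\alpha_j(t)\Pi_t\tilde\psi_j$, where the sum is finite, the
$\alpha_j$ are smooth and periodic, and $\tilde\psi_j\in\bigcup_nX_n$. By density
the identity holds for all invariant test fields, and by averaging for all test
fields. Finally, \eqref{eq:energy} follows from \eqref{eq:Galerkin}, $\sigma_n\ge0$
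and lower semicontinuity.
\end{proof}

The next lemma is the classical maximum principle for the swirl, in a form that
applies to weak solutions. Its constant does not depend on the meridional flow.

\begin{lem}\label{lem:swirl}
Let $\G=\G_\infty$, and let $v\in L^\infty_{\rm loc}(I;L^2)$ be an axisymmetric
solution of \eqref{eq:damped} with a bounded function $\sigma\ge0$. Put $u=U+v$,
$k=\sup|rU_\theta|$ and $\xi=ru_\theta$. Let $\xi^+=(|\xi|-k)_+$, extended by zero
outside $O_t$. Then
\begin{equation}\label{eq:swirl}
\frac{\mathrm d}{\mathrm dt}\|\xi^+\|_2^2+\nu\|\nabla\xi^+\|_2^2\le C\|f_\theta\|_2^2
\quad\text{in }\mathcal D'(I),
\end{equation}
where $C$ depends only on $\nu$ and $b$.
\end{lem}

\begin{proof}
Note that $k<\infty$, because $U_\theta=0$ for $|x|\ge b$. For axisymmetric
$\phi$, the field $\phi\,(-x_2,x_1,0)$ is solenoidal. Using it as a test field,
we find that $\xi=x_1u_2-x_2u_1$ satisfies
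\begin{equation}\label{eq:xi}
\pd_t\xi+(u-\kappa e_z)\cdot\nabla\xi-\nu\Delta\xi+\frac{2\nu}r\pd_r\xi
+\sigma(\xi-rU_\theta)=rf_\theta
\end{equation}
in the sense of distributions in $O_t$. Here
$r^{-1}\pd_r\xi=\pd_1u_2-\pd_2u_1$ is square integrable. Let $\beta$ be the even
convex function with $\beta(0)=0$ and
$\beta'(s)=\operatorname{sign}(s)\min\{(|s|-k)_+,n\}$. Since $|\xi|\le k$ on
$\pd O_t$, the function $\beta'(\xi)$ is bounded and belongs to $H_0^1(O_t)$.

We may test \eqref{eq:xi} with $\beta'(\xi)$. Indeed, $\hat\xi=\xi\circ\Phi_t$
belongs locally in time to $L^2(H^1(O))$, and $\pd_t\hat\xi$ belongs locally in
time to $L^2(H^{-1}(O))+L^1(L^1(O))$. Mollification of $\hat\xi$ in time preserves
the bound $|\hat\xi|\le k$ on $\pd O$. It therefore justifies the chain rule for
$\int_O\beta(\hat\xi)\det D\Phi_t\dd y$. As $\beta(\xi)$ vanishes on $\pd O_t$, the
first term of \eqref{eq:xi} contributes
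$\frac{\mathrm d}{\mathrm dt}\int_{O_t}\beta(\xi)\dd x$.

The convection term contributes zero, and the damping term is nonnegative.
Extending $\beta(\xi)$ by zero, we also have
\[
\int_{O_t}\frac1r\pd_r\xi\,\beta'(\xi)\dd x=2\pi\iint\pd_r\beta(\xi)\dd r\dd z=0 .
\]
The boundary value at $r=0$ vanishes for almost every $z$, because
$\iint r^{-1}\beta(\xi)^2\dd r\dd z\le Cn^2\int_{O_t}u_\theta^2\dd x<\infty$.
Hence
\[
\frac{\mathrm d}{\mathrm dt}\int_{O_t}\beta(\xi)\dd x+\nu\|\nabla\beta'(\xi)\|_2^2
\le\|rf_\theta\|_{6/5}\|\beta'(\xi)\|_6
\le\frac\nu2\|\nabla\beta'(\xi)\|_2^2+C\|f_\theta\|_2^2 .
\]
Letting $n\to\infty$, we obtain \eqref{eq:swirl}.
\end{proof}

We record two further estimates. Since $|\nabla U|\le C(1+|x|)^{-3}$, Hardy's
inequality gives $\rho\geq b$ and $C_0>0$ such that
\begin{equation}\label{eq:quad}
|(v\cdot\nabla U,v)|\le\frac\nu4\|\nabla v\|_2^2+C_0\|v\|_{2,\rho}^2
\end{equation}
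for all $v\in V$ that vanish outside $\Omega_t$. Then \eqref{eq:energy} implies
\begin{equation}\label{eq:energy2}
\frac{\mathrm d}{\mathrm dt}\|v\|_2^2+\nu\|\nabla v\|_2^2
\le\frac2\nu\|g\|_{V'}^2+2C_0\|v\|_{2,\rho}^2 .
\end{equation}
Next, let $N\geq 1$ be given, and let $R>N$ in the exterior case. Every solution
of \eqref{eq:damped} with $0\le\sigma\le\sigma_*$ satisfies \eqref{eq:almostEuler}
for test fields supported in $O_t\cap B_N$, with
\begin{equation}\label{eq:gamma}
\gamma(t)=C\big(1+\|g(t)\|_{V'}\big),\qquad C=C(\nu,\kappa,U,N)\ge1 .
\end{equation}
This follows from $(v\cdot\nabla v,\varphi)=-(v\otimes v,\nabla\varphi)$ and
$\|v\|_{2,N}\le CN\|\nabla v\|_2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $N$ from Theorem~\ref{thm:key}, with $\rho$ from \eqref{eq:quad} and
$\eps=\nu/(24C_0)$. In the exterior case let $R>\max\{b,N\}$. Let $v$ be given by
Lemma~\ref{lem:damped}. We integrate \eqref{eq:energy2} over $\T$ and apply
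\eqref{eq:key}, in which $J$ consists of three periods. This yields
\begin{equation}\label{eq:apriori}
\frac{3\nu}4\int_\T\|\nabla v\|_2^2\dd t
\le\frac2\nu\int_\T\|g\|_{V'}^2\dd t
+6C_0N\int_\T\big(\|r(v-Pv)\|_{2,N}^2+\gamma^2\big)\dd t .
\end{equation}
As $v$ is axisymmetric, $|r(v-Pv)|=|rv_\theta|\le\xi^++2k$. Integrating
\eqref{eq:swirl} over $\T$ and using Sobolev's inequality, we bound the
right-hand side of \eqref{eq:apriori} in terms of the data. Thus
\begin{equation}\label{eq:K0}
\int_\T\|\nabla v\|_2^2\dd t\le K_0,
\end{equation}
where $K_0$ depends neither on $K$ nor on $R$.

Poincar\'e's inequality in $O_t$, \eqref{eq:K0} and \eqref{eq:energy2} now give
$\esssup_\T\|v\|_2^2\le K_1$. The constant $K_1$ may depend on $R$, but not on
$K$. If we choose $K>K_1$, then $\sigma\equiv0$. For bounded $\Omega$ we have
found the required solution.

For exterior $\Omega$ we have found solutions $v_R$ of \eqref{eq:weak} in
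$\Omega_t\cap B_R$ that satisfy \eqref{eq:K0} and \eqref{eq:energy.mean}. For
each solenoidal $\psi\in C_c^\infty(\Omega)^3$, the equation bounds
$(v_R,\Pi_t\psi)$ in $BV$ uniformly for large $R$. By Lemma~\ref{lem:compact}, a
sequence $v_{R_k}$ with $R_k\to\infty$ converges to some $v$ strongly in
$L^2(\T;L^2_{\rm loc})$ and weakly in $L^2(\T;V)$. Hence $v$ is axisymmetric,
vanishes outside $\Omega_t$, and satisfies \eqref{eq:weak}. The part of
$(v_R\cdot\nabla U,v_R)$ that comes from $|x|>R'$ is at most
$C\|\nabla v_R\|_2^2/R'$. So this term converges after integration in time, and
\eqref{eq:energy.mean} passes to the limit.

If $f$ and $h$ are swirl-free, we take $U$ swirl-free. Then $k=0$, and
\eqref{eq:swirl} shows that $u_\theta=0$ in each $O_t$, hence also in the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:absorbing}]
Here $O_t=\Omega_t\subset B_\rho$ and $\sigma=0$. Put $I_j=(jT,(j+1)T)$ and
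$y_j=\esssup_{I_j}\|v\|_2^2$. Gronwall's inequality, applied to
\eqref{eq:energy2}, gives a constant $C_1$, independent of the solution, such that
for $j\ge3$
\[
y_{j+1}\le C_1\Big(\int_{I_j}\|v\|_2^2\dd t+1\Big),\qquad
\int_{(j-1)T}^{(j+2)T}\|\nabla v\|_2^2\dd t\le C_1(y_{j-2}+1).
\]
Take $N$ from Theorem~\ref{thm:key} with $\eps=1/(2C_1^2)$. By \eqref{eq:swirl}
and Poincar\'e's inequality, $\|\xi^+(t)\|_2$ is eventually bounded by a constant
that does not depend on the solution. The same is then true of the last
integral in \eqref{eq:key}, with $t_0=jT$ and $\gamma$ from \eqref{eq:gamma}. For
all large $j$ we thus have
\[
y_{j+1}\le\tfrac12y_{j-2}+C_2,
\]
where $C_2$ is independent of the solution. Hence $\limsup_jy_j\le2C_2$, and the
claim follows since $U$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dihedral}]
Choose $\rho$ and $C_0$ such that \eqref{eq:quad} holds for $U^0$, with $\nu/8$
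in place of $\nu/4$. Take $N$ from Theorem~\ref{thm:key} for the family
$(\Omega_t)$, this $\rho$, and $\eps=\nu/(24C_0)$. Choose $\delta\le1/N$ so small
that the closed $\delta$-neighbourhood of each $\Gamma_t$ lies in $B_b$. With
$C_N$ from \eqref{eq:mfold}, choose $m_0$ such that
\[
6C_0N^3C_N^2m_0^{-2}\le\nu/4 .
\]
These choices depend only on $\nu$, $(\Omega_t)$ and $U^0$.

The field $h-U^0$ is smooth on $\pd\Omega_t'$ and has zero flux through each
component. By Lemma~\ref{lem:ext}(ii), it has a $\G_m$-invariant extension $U^1$
with
\[
|(v\cdot\nabla U^1,v)|=|(v\cdot\nabla v,U^1)|\le\frac\nu8\|\nabla v\|_2^2
\]
for all $v\in V$ that vanish outside $\Omega_t'$. So $U=U^0+U^1$ is a
$\G_m$-invariant extension of $h$, and it satisfies \eqref{eq:quad} with the
constants chosen above.

Let $v$ be given by Lemma~\ref{lem:damped} for the family $(\Omega_t')$, with $R$
large in the exterior case. Then $v$ vanishes outside $\Omega_t$. Since
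$\delta\le1/N$, it satisfies \eqref{eq:almostEuler} for all test fields that occur
in Theorem~\ref{thm:key}. Hence \eqref{eq:apriori} holds. By \eqref{eq:mfold} and
the choice of $m_0$,
\[
6C_0N\|r(v-Pv)\|_{2,N}^2\le\frac\nu4\|\nabla v\|_2^2 ,
\]
so this term is absorbed by the left-hand side of \eqref{eq:apriori}. We arrive
at \eqref{eq:K0}, with $K_0$ independent of $K$ and $R$. The damping is removed,
and the limit $R\to\infty$ is taken, exactly as in the proof of
Theorem~\ref{thm:main}.
\end{proof}

\end{document}
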